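\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Ergodicity without center bunching]{Separation of hyperbolic components and ergodicity without center bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider conservative diffeomorphisms that preserve a fibration by surfaces. We prove that two ergodic components with non-zero Lyapunov exponents along the fibers are never intermingled.

In the partially hyperbolic setting this gives a case of the conjecture of C. Pugh and M. Shub that essential accessibility implies ergodicity, with no bunching, domination or blenders along the fibers. Over an Anosov base, and with non-zero exponents, ergodicity is equivalent to topological transitivity. The full conjecture is not settled here.
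\end{abstract}

\maketitle

\section{Introduction}

The ergodic components of a smooth hyperbolic measure have positive volume, by a theorem of Ya. Pesin \cite{pesin}. F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures identified them with ergodic homoclinic classes, and used blenders to merge them into one \cite{rrtu1}. This paper gives another way of merging components, based on planar topology and the preservation of area. It requires no perturbation, but it is limited to maps that preserve a fibration by surfaces.

\subsection{Hyperbolic components of surface extensions}
Let $\pi:M\to X$ be a smooth bundle of closed connected manifolds whose fibers $S_x$ are connected surfaces. Let $f:M\to M$ be a $C^{1+\alpha}$ diffeomorphism, $0<\alpha\le1$, preserving a smooth probability measure $m$. We call $f$ a \emph{surface extension} of $T:X\to X$ if $\pi\circ f=T\circ\pi$.

The measure $\nu=\pi_*m$ is then $T$-invariant. The conditional measures $m_x$ on the fibers are smooth areas, and $f_*m_x=m_{Tx}$. Hence the Lyapunov exponents along the fibers are of the form $\pm\lambda(z)$, with $\lambda(z)\ge0$. Put
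$$Z=\{z\in M:\lambda(z)>0\}.$$
For a measurable set $\Lambda$, write $\Lambda_x=\Lambda\cap S_x$, and let $\supp_x\Lambda$ be the support of $m_x|_{\Lambda_x}$.

\begin{maintheorem}\label{thmA}
Let $f$ be a surface extension of an ergodic map $(T,\nu)$. Then:
\begin{enumerate}
\item $Z$ is, modulo zero, a union of at most countably many ergodic components of positive measure.
\item Let $\Lambda$ and $\Lambda'$ be two different such components. Almost every $z\in\Lambda$ lies in an open topological disk $D$ of its fiber $S_x$ such that
$$\partial D\subset\supp_x\Lambda\qquad\text{and}\qquad D\cap\supp_x\Lambda'=\emptyset.$$
\end{enumerate}
\end{maintheorem}

The first item is a fibered form of Pesin's theorem. The main point is the second one.

The closest earlier result concerns a single surface diffeomorphism: if it is transitive, it has at most one SRB measure \cite{rrtu2}. We borrow from that work the use of rectangles with stable and unstable sides, which also play a central role in the work of J. Buzzi, S. Crovisier and O. Sarig \cite{bcs}. For a single map, hyperbolic periodic points provide invariant curves that are too large to fit in a small rectangle. A typical fiber of an extension has no periodic points, and we have no lower bound for the size of its invariant curves. We use a lower bound on area instead (Proposition \ref{mass}).

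\subsection{A conjecture of C. Pugh and M. Shub concerning accessibility}
The following is one of the two halves of the Pugh--Shub program. Definitions are recalled in \S\ref{ph}.

\begin{conjecture}[C. Pugh, M. Shub \cite{ps}]\label{conj}
A $C^2$ conservative partially hyperbolic diffeomorphism with the essential accessibility property is ergodic.
\end{conjecture}

K. Burns and A. Wilkinson proved it under center bunching \cite{bw}, a condition that holds when the center is one-dimensional; see also \cite{rru}. A. Avila, J. Bochi and A. Wilkinson introduced a non-uniform version of that condition \cite{abw}. K. Burns, D. Dolgopyat and Ya. Pesin proved ergodicity without bunching when the center exponents are all negative, or all positive, on a set of positive measure \cite{bdp}.

The case of non-zero exponents with mixed signs is raised in \cite{rrtu1}. It is treated there, and by A. Avila, S. Crovisier and A. Wilkinson \cite{acw}, using a dominated splitting and blenders. Recently B. Cooper studied stable ergodicity for two-dimensional centers under an assumption of expansion on average \cite{cooper}.

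We call a surface extension \emph{partially hyperbolic} if the following hold: $f$ and $T$ are partially hyperbolic, the fibers are tangent to the center bundle of $f$, and $D\pi$ maps the strong bundles of $f$ isomorphically onto those of $T$. We allow $T$ to be Anosov, in which case it counts as center bunched.

\begin{maintheorem}\label{thmB}
Let $f$ be a $C^2$ partially hyperbolic surface extension of a center bunched diffeomorphism $T$. If $f$ is essentially accessible, then $Z$ is a null set or a single ergodic component. In particular, $f$ is ergodic if $\lambda>0$ almost everywhere.
\end{maintheorem}

Only the base is required to be bunched, and the center of $f$ may have any dimension $\ge2$. Over an Anosov base, accessibility can be replaced by transitivity. Moreover, the ergodic components are then compact modulo zero, like the basic sets of S. Smale.

\begin{maintheorem}\label{thmC}
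Let $f$ be a $C^{1+\alpha}$ partially hyperbolic surface extension of an Anosov diffeomorphism.
\begin{enumerate}
\item Two different ergodic components in $Z$ are contained, modulo zero, in disjoint invariant open $su$-saturated sets.
\end{enumerate}
If moreover $\lambda>0$ almost everywhere, then:
\begin{enumerate}
\setcounter{enumi}{1}
\item Every ergodic component coincides modulo zero with a compact invariant $su$-saturated set.
\item $f$ is ergodic if and only if it is topologically transitive.
\item If $f$ is essentially accessible, then it is Bernoulli.
\end{enumerate}
\end{maintheorem}

These results fall short of Conjecture \ref{conj} in two ways. They do not cover maps without an invariant fibration by surfaces. For surface extensions, they say nothing about the set where $\lambda=0$.

Section \ref{sketch} outlines the argument, and Section \ref{prel} collects the background. Theorem \ref{thmA} is proved in Section \ref{criterion}, and Theorems \ref{thmB} and \ref{thmC} in Section \ref{final}.

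\section{Sketch of the proof}\label{sketch}

Almost every point of $Z$ has a stable curve and an unstable curve inside its fiber. A subset of a fiber is called saturated if it essentially contains the two curves of its points.

A saturated subset of an ergodic component $\Lambda'$ either is null or has area at least $c(\Lambda')>0$. To see this, we iterate the set until it meets a Pesin block, where the local product structure forces it to be large. Iteration does not change its area.

Next, surround a typical point of another component $\Lambda$ by a rectangle $D$ of area less than $c(\Lambda')$, with sides on curves of $\Lambda$. Curves of the two components that are of the same type cannot meet. Curves of opposite types do not meet either, if the sides are chosen typically, because holonomies in a Pesin block of a surface are Lipschitz. So $\Lambda'\cap D$ is saturated, and it must be null.

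In the partially hyperbolic case, the supports $\supp_x\Lambda'$ fit together into an $su$-saturated set. Essential accessibility gives this set full measure, which leaves no room for $D$.

\section{Preliminaries}\label{prel}

\subsection{Non-uniform hyperbolicity along the fibers}
We use Pesin theory for the maps $f:S_x\to S_{Tx}$; see \cite{bp,lq,brh}. In this subsection and in Section \ref{criterion}, $E^s$ and $E^u$ denote the Oseledets lines tangent to the fibers, and all curves lie in fibers.

Up to a null set, $Z$ is a countable union of compact sets called \emph{blocks}. A compact subset of a block is again a block. Each block $P$ has constants $\chi>0$, $\ell>1$ and $0<\eps<\alpha\chi/100$ for which the following statements hold, together with their analogues for $f^{-1}$.

\begin{enumerate}
\item[(P1)] For $z\in P$ and $n\ge0$ there is a chart $\Phi_n=\exp_{f^nz}\circ L_n$ of the fiber. The linear map $L_n$ sends the horizontal axis to $E^u$ and the vertical axis to $E^s$, with $\|L_n\|\le\ell$ and $\|L_n^{-1}\|\le\ell e^{\eps n}$. On the ball of radius $\ell^{-1}e^{-\eps n}$, the map $F_n=\Phi_{n+1}^{-1}\circ f\circ\Phi_n$ satisfies
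$$DF_n(0)=\operatorname{diag}(A_n,B_n),\qquad e^\chi\le|A_n|\le\ell,\qquad |B_n|\le e^{-\chi},$$
$$\|DF_n(v)-DF_n(0)\|\le\ell e^{\eps n}|v|^\alpha.$$

\item[(P2)] Through each $z\in P$ passes a $C^1$ arc $V^s(z)$ tangent to $E^s(z)$, which depends continuously on $z\in P$ in the $C^1$ topology. For $y,y'\in V^s(z)$ and $n\ge0$,
$$d(f^ny,f^ny')\le\ell e^{-\chi n}d(y,y').$$

\item[(P3)] For almost every $z\in Z$, the points of its fiber whose forward orbits approach that of $z$ exponentially form an immersed $C^1$ curve $W^s(z)$. Let $V^s_\delta(z)$ be the subarc of $V^s(z)$ of radius $\delta>0$ about $z$. For almost every $z\in P$,
$$W^s(z)=\bigcup_{n\ge0,\ f^nz\in P}f^{-n}V^s_\delta(f^nz).$$
\end{enumerate}

\subsection{The ergodic decomposition}\label{decomp}
Let $\mu^\pm(z)$ be the limit of $\frac1n\sum_{j=0}^{n-1}\delta_{f^{\pm j}z}$, when it exists. Forward asymptotic points have the same $\mu^+$, and backward asymptotic points have the same $\mu^-$. Almost everywhere $\mu^+=\mu^-$, and this measure is the ergodic component of the point.

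Thus every invariant set $\Lambda$ coincides modulo zero with both of the sets
$$\Lambda^\pm=\{z:\mu^\pm(z)\in\mathcal B\},$$
for some Borel set $\mathcal B$ of measures. If $\Lambda$ is an ergodic component of positive measure, we take for $\mathcal B$ the single measure $m|_\Lambda/m(\Lambda)$. For two different components, the sets $\Lambda^+$ are then disjoint, and so are the sets $\Lambda^-$.

\subsection{Partial hyperbolicity and holonomies}\label{ph}
A diffeomorphism is \emph{partially hyperbolic} if the tangent bundle has an invariant splitting $E^{ss}\oplus E^c\oplus E^{uu}$ as follows. For some metric, $E^{ss}$ is contracted, $E^{uu}$ is expanded, and at each point the rates on $E^c$ lie strictly between those of the two strong bundles.

A set is \emph{$su$-saturated} if it is a union of strong stable leaves and a union of strong unstable leaves. \emph{Essential accessibility} means that every measurable $su$-saturated set has zero or full measure.

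The map $T$ is \emph{center bunched} if, for some metric, both $\|DT|_{E^{ss}}\|$ and $\|(DT|_{E^{uu}})^{-1}\|$ are at each point smaller than
$$\big(\|DT|_{E^c}\|\,\|(DT|_{E^c})^{-1}\|\big)^{-1}.$$

Let $f$ be a partially hyperbolic surface extension. Its strong leaves project diffeomorphically onto those of $T$. If $x$ and $x'$ lie on the same strong stable leaf, sliding along leaves defines a homeomorphism $h^s_{x,x'}:S_x\to S_{x'}$. It depends continuously on the pair, for $x'$ in the local leaf of $x$. The maps $h^u_{x,x'}$ are defined in the same way.

\begin{lemma}\label{area}
The holonomies $h^s_{x,x'}$ and $h^u_{x,x'}$ send $m_x$ to $m_{x'}$.
\end{lemma}

\begin{proof}
Take small disks $\Delta\ni x$ and $\Delta'\ni x'$ transverse to the strong stable foliation of $T$ and related by its holonomy. The strong stable holonomy from $\pi^{-1}\Delta$ to $\pi^{-1}\Delta'$ is absolutely continuous. Its Jacobian is the infinite product of the ratios of the Jacobians of $f$ along the iterates of the two transversals \cite{brp,ps}.

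On each transversal, use the volume obtained from the volume of the base disk and the fiber areas. Since $f$ preserves the fiber areas, the product is the same as the one for $T$. So the fiber maps preserve area over almost every point of $\Delta$, and over every point by continuity. The unstable case is symmetric.
\end{proof}

Consider the bundle over $X$ whose fiber at $x$ is the compact metrizable space of measures on $S_x$ of mass at most one. The holonomies act on it by push-forward. A section is \emph{$s$-invariant} or \emph{$u$-invariant} if it is preserved by all the corresponding holonomies. We need the following case of \cite[Theorem D]{asv}.

\begin{theorem}[A. Avila, J. Santamaria, M. Viana]\label{asv}
Let $T$ be $C^2$, conservative, partially hyperbolic and center bunched. Suppose that a measurable section coincides almost everywhere with an $s$-invariant section and with a $u$-invariant section. Then it coincides almost everywhere with a section that is both $s$- and $u$-invariant, defined on an $su$-saturated set of full measure.
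\end{theorem}

\section{A criterion for separation}\label{criterion}

We prove Theorem \ref{thmA}. Partial hyperbolicity plays no role in this section. The letter $C$ denotes constants that depend only on the block under consideration.

\subsection{Lipschitz holonomies}
Let $P$ be a block and $z_0\in P\cap S_x$. Use exponential coordinates $(a,b)$ on $S_x$, centered at $z_0$, whose axes are given by unit vectors of $E^u(z_0)$ and $E^s(z_0)$. Fix $r>0$, small in terms of $P$. We call $[-r,r]^2$ the \emph{box} at $z_0$, and $[-r/2,r/2]^2$ its \emph{core}.

By (P2), for each $y\in P$ in the core, $V^s(y)$ contains a graph $a=\sigma_y(b)$, $|b|\le r$, of slope at most $1/10$. Likewise $V^u(y)$ contains a graph $b=\upsilon_y(a)$, $|a|\le r$.

The next estimate is classical in spirit; compare \cite[\S4]{ly} and \cite{bcs}. We include the proof because we need it in each individual fiber.

\begin{lemma}\label{lip}
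If $r$ is small enough, then for all $y,y'\in P$ in the core and all $b,b'\in[-r,r]$,
$$|\sigma_y(b)-\sigma_{y'}(b)|\le C\,|\sigma_y(b')-\sigma_{y'}(b')|.$$
The same holds for the unstable graphs.
\end{lemma}

\begin{proof}
Let $I$ and $J$ be the horizontal segments that join the two graphs at heights $b$ and $b'$. We may assume that $I$ is not a point. Let $I_n$ and $J_n$ be their images under $f^n$, read in the charts (P1) of $y$. Write $w(\cdot)$ for the length of the horizontal projection in a chart. For small $r$, the curves $I_0$ and $J_0$ have slope at most $1$, and their widths are comparable to $|I|$ and $|J|$.

Choose $\rho>0$ small in terms of $P$, and then $r$ much smaller than $\rho$. Let $N\le\infty$ be the first time at which
\begin{equation}\label{stop}
\max\{w(I_N),w(J_N)\}\ge\rho e^{-\chi N/2}.
\end{equation}
We claim that $I_n$ and $J_n$ have slope at most $1$ for $n\le N$. Suppose this holds for some $n<N$. Each of the two curves has an endpoint on $f^nV^s(y)$, at distance at most $Cre^{-(\chi-\eps)n}$ from the origin. So both curves lie within $C\rho e^{-\chi n/2}$ of the origin, and on them
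$$\|DF_n-DF_n(0)\|\le\eta_n:=C\rho^\alpha e^{-\alpha\chi n/4}.$$
For small $\rho$, the slopes therefore remain at most $1$, which proves the claim. Also, both widths are multiplied by $|A_n|(1+O(\eta_n))$.

Since $\sum\eta_n$ is small, $N$ is finite, and
\begin{equation}\label{dist}
w(I_N)\asymp|I|\prod_{n<N}|A_n|,\qquad w(J_N)\asymp|J|\prod_{n<N}|A_n|,
\end{equation}
with constants depending only on $P$.

One endpoint of $I$ and one of $J$ lie on $V^s(y)$, and the other two lie on $V^s(y')$. Hence (P1) and (P2) give
$$|w(I_N)-w(J_N)|\le Cre^{-(\chi-\eps)N}\le\tfrac12\rho e^{-\chi N/2}.$$
By \eqref{stop}, the two widths differ by a factor of at most $2$. Then \eqref{dist} gives $|I|\le C|J|$.
\end{proof}

In particular, two stable graphs are either disjoint or equal. We label each one by the number $c=\sigma_y(0)$, write $\sigma_c$ for both the function and its graph, and let $\mathcal C^s$ be the compact set of labels. Let $\mathcal L^s$ be the union of these graphs. Lemma \ref{lip} says that
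\begin{equation}\label{bilip}
\mathcal C^s\times[-r,r]\longrightarrow\mathcal L^s,\qquad (c,b)\longmapsto(\sigma_c(b),b)
\end{equation}
is bi-Lipschitz. So it changes areas by a bounded factor, and Fubini's theorem applies along the graphs. We define $\upsilon_d$, $\mathcal C^u$ and $\mathcal L^u$ in the same way.

\begin{lemma}\label{null}
For almost every $x$, the following holds for every null set $\mathcal N\subset S_x$. For almost every $y\in Z_x$, the set $\mathcal N$ has zero length in $W^s(y)$ and in $W^u(y)$.
\end{lemma}

\begin{proof}
In a box, the labels $c$ for which $\sigma_c$ meets $\mathcal N$ in positive length form a null set, by \eqref{bilip}. The union of these graphs is therefore null. Finitely many cores cover the intersection of a block $P$ with a fiber. This proves the statement for $y\in P$ and the arcs $V^s_\delta(y)$, with $\delta$ small in terms of $P$. Apply this to the sets $f^n\mathcal N$, and use (P3). The unstable case is symmetric.
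\end{proof}

\subsection{Saturated sets are large}

\begin{definition}
A measurable set $E\subset Z_x$ is \emph{saturated} if, for almost every $y\in E$, almost every point of $W^s(y)$ and of $W^u(y)$ belongs to $E$. On the curves, ``almost every'' refers to length.
\end{definition}

The image of a saturated set under $f^n$ is saturated and has the same area.

If $\Lambda\subset Z$ is invariant, then $\Lambda_x$ is saturated for almost every $x$. Indeed, $W^s(y)\subset\Lambda^+$ for almost every $y\in\Lambda$, and Lemma \ref{null} applies to the null set $\Lambda^+_x\setminus\Lambda_x$. The same argument works for $W^u$ and $\Lambda^-$.

\begin{proposition}\label{mass}
Every invariant set $Y\subset Z$ of positive measure contains an invariant set $Y'$ of positive measure with the following property. There is $c_0>0$ such that, for almost every $x$, every saturated set $E\subset Y'_x$ satisfies
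$$m_x(E)=0\qquad\text{or}\qquad m_x(E)\ge c_0.$$
\end{proposition}

\begin{proof}
Take a block $P\subset Y$ of positive measure. Choose $\delta>0$ so that, for all $z\in P$, the arc $V^s_\delta(z)$ lies in the core of the box at $z$. Let $l(z)$ be the length of $P\cap V^s_\delta(z)$. By \eqref{bilip} and Fubini's theorem, $l>0$ almost everywhere on $P$. Choose $l_0>0$ such that $P_0=\{z\in P:l(z)\ge l_0\}$ has positive measure, and put $Y'=\bigcup_{n\in\mathbb Z}f^nP_0$.

Suppose that Lemma \ref{null} holds along the orbit of $x$, and let $E\subset Y'_x$ be saturated and of positive area. After replacing $E$ by an iterate, we may assume that $E\cap P_0$ has positive area.

Let $\mathcal N\subset E$ be the null set of points at which the sa\-tu\-ra\-tion property fails. By Lemma \ref{null}, there is $y\in(E\cap P_0)\setminus\mathcal N$ such that $\mathcal N$ has zero length in $W^s(y)$. Then
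$$Q=P\cap V^s_\delta(y)\cap(E\setminus\mathcal N)$$
has length at least $l_0$.

Work in the box at $y$. Stable and unstable graphs are uniformly transverse. So, by Lemma \ref{lip}, the labels of the unstable graphs through the points of $Q$ form a set of measure at least $l_0/C$. Almost every point of each of these graphs belongs to $E$. The unstable version of \eqref{bilip} now gives $m_x(E)\ge c_0$, where $c_0>0$ depends only on $P$, $r$ and $l_0$.
\end{proof}

\subsection{Proof of (A.1)}
Let $Y'$ and $c_0$ be as in Proposition \ref{mass}, and let $\Lambda\subset Y'$ be invariant. The function $x\mapsto m_x(\Lambda_x)$ is $T$-invariant, so it equals $m(\Lambda)$ almost everywhere. Since $\Lambda_x$ is saturated, either $m(\Lambda)=0$ or $m(\Lambda)\ge c_0$. Thus $Y'$ is a finite union of ergodic components.

We have shown that every invariant subset of $Z$ of positive measure contains an ergodic component of positive measure. Item (1) follows by exhaustion. \qed

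\subsection{Proof of (A.2)}
Apply Proposition \ref{mass} to $Y=\Lambda'$. By ergodicity, $Y'=\Lambda'$ modulo zero. Let $c_0$ be the resulting constant.

Almost all of $\Lambda$ is covered by countably many blocks $P\subset\Lambda^+\cap\Lambda^-$. Fix one of them, a typical $x$, and a box at a point of $P\cap S_x$. It suffices to construct $D$ for almost every point of $P$ in the core. Note that
\begin{equation}\label{incl}
\mathcal L^s\subset\Lambda^+\qquad\text{and}\qquad\mathcal L^u\subset\Lambda^-.
\end{equation}

Call a label $c\in\mathcal C^s$ \emph{good} if
\begin{enumerate}
\item[(i)] $\sigma_c\subset\supp_x\Lambda$, and
\item[(ii)] for almost every $y\in\Lambda'_x$, neither $W^s(y)$ nor $W^u(y)$ meets $\sigma_c$.
\end{enumerate}
Good labels in $\mathcal C^u$ are defined in the same way.

\begin{lemma}\label{good}
Almost every label is good.
\end{lemma}

\begin{proof}
We treat $\mathcal C^s$. By \eqref{incl}, almost every point of $\mathcal L^s$ belongs to $\supp_x\Lambda$. This set is closed, so Fubini's theorem gives (i) for almost every $c$.

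For almost every $y\in\Lambda'_x$ we have $W^s(y)\subset(\Lambda')^+$. Hence $W^s(y)$ is disjoint from $\mathcal L^s$, by \eqref{incl}.

Now consider $W^u(y)$. The set $\Lambda'_x$ is saturated, and it agrees with $(\Lambda')^+_x$ up to a null set. By Lemma \ref{null}, for almost every $y\in\Lambda'_x$, almost every point of $W^u(y)$ lies in $(\Lambda')^+$. Therefore $W^u(y)\cap\mathcal L^s$ has zero length.

The projection $\mathcal L^s\to\mathcal C^s$ is Lipschitz, by \eqref{bilip}. It follows that
$$\{c\in\mathcal C^s:\sigma_c\cap W^u(y)\ne\emptyset\}$$
has measure zero. No transversality between $W^u(y)$ and the graphs is needed here.

The set of pairs $(y,c)$ with $\sigma_c\cap W^u(y)\neq\emptyset$ is measurable, by (P2) and (P3). Fubini's theorem in $(y,c)$ gives (ii) for almost every $c$.
\end{proof}

By \eqref{bilip} and its unstable version, for almost every $z\in P$ in the core, the two labels $c(z)$ and $d(z)$ are density points of $\mathcal C^s$ and $\mathcal C^u$. So there are good labels
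$$c_-<c(z)<c_+,\qquad d_-<d(z)<d_+,$$
arbitrarily close to $c(z)$ and $d(z)$. Let
$$D=\{(a,b):\ \sigma_{c_-}(b)<a<\sigma_{c_+}(b),\ \ \upsilon_{d_-}(a)<b<\upsilon_{d_+}(a)\}.$$
This is an open curvilinear rectangle containing $z$. By Lemma \ref{lip}, we can choose the labels so that $m_x(D)<c_0$. By (i), $\partial D\subset\supp_x\Lambda$.

For almost every $y\in\Lambda'_x\cap D$, the curves $W^s(y)$ and $W^u(y)$ avoid $\partial D$, by (ii). They are connected, so they lie in $D$. Since $\Lambda'_x$ is saturated, so is $\Lambda'_x\cap D$. Its area is less than $c_0$, and hence it is zero. As $D$ is open, $D\cap\supp_x\Lambda'=\emptyset$. \qed

\section{Proof of Theorems \ref{thmB} and \ref{thmC}}\label{final}

Throughout this section, $f$ is a partially hyperbolic surface extension. In both theorems $(T,\nu)$ is ergodic, so Theorem \ref{thmA} applies. This is classical when $T$ is Anosov. In Theorem \ref{thmB}, $T$ is essentially accessible, because the preimage under $\pi$ of an $su$-saturated set is $su$-saturated. Its ergodicity then follows from \cite{bw}.

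\subsection{The supports are saturated}

\begin{proposition}\label{support}
Under the hypotheses of Theorem \ref{thmB} or of Theorem \ref{thmC}, let $\Lambda$ be an ergodic component of positive measure. There is a measurable $su$-saturated set $K$ with $K_x=\supp_x\Lambda$ for almost every $x$.

If $T$ is Anosov, $K$ can be taken compact and invariant, and every open set that meets $K$ meets $\Lambda$ in positive measure.
\end{proposition}

\begin{proof}
Put $\Psi^\pm(x)=m_x|_{\Lambda^\pm_x}$. The set $\Lambda^+$ is a union of strong stable leaves, so $\Psi^+$ is $s$-invariant, by Lemma \ref{area}. Likewise $\Psi^-$ is $u$-invariant. The two sections agree on a set $G\subset X$ of full measure.

If $T$ is not Anosov, Theorem \ref{asv} gives a section $\Psi$ that is both $s$- and $u$-invariant and equals $\Psi^\pm$ almost everywhere. It is defined on an $su$-saturated set of full measure. We take $K=\bigcup_x\supp\Psi(x)$. This set is $su$-saturated, since holonomies are homeomorphisms.

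If $T$ is Anosov, we obtain $\Psi$ directly. For almost every $x_0$, almost every point of its local stable leaf lies in $G$. For $x$ near $x_0$, let $x'$ be the intersection of that leaf with the local unstable leaf of $x$. By absolute continuity, $x'\in G$ for almost every $x$, and then
\begin{equation}\label{section}
\Psi^-(x)=(h^u_{x',x}\circ h^s_{x_0,x'})_*\Psi^+(x_0).
\end{equation}
The right-hand side is continuous in $x$ on a neighborhood of $x_0$ of uniform size. So $\Psi^\pm$ agree almost everywhere with a continuous section $\Psi$ on $X$.

The relations expressing $s$-invariance, $u$-invariance and $f$-invariance of $\Psi$ hold on dense sets, and hence everywhere. Define $K$ as before. By \eqref{section}, it is locally the image of a product with a compact set under a homeomorphism. So $K$ is compact.

Finally, suppose that an open set $U$ meets $K_x$. Then $\Psi(x)(U)>0$. By continuity this persists in nearby fibers, so $m(U\cap\Lambda)>0$.
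\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Suppose that $Z$ contains two different ergodic components $\Lambda$ and $\Lambda'$. Let $K'$ be the set that Proposition \ref{support} associates to $\Lambda'$. It is $su$-saturated and contains almost every point of $\Lambda'$. By essential accessibility, it has full measure. But $m(\Lambda\cap K')=0$, by (A.2), which is a contradiction. The theorem now follows from (A.1). \qed

\subsection{Proof of Theorem \ref{thmC}}
Let $\Lambda\ne\Lambda'$ be ergodic components in $Z$, and let $K$ and $K'$ be the compact sets given by Proposition \ref{support}.

\emph{Item (1).} By (A.2), there is a connected open subset $D$ of some fiber such that
\begin{equation}\label{trap}
\partial D\subset K,\qquad D\cap K\ne\emptyset,\qquad D\cap K'=\emptyset,
\end{equation}
where the boundary is taken in the fiber.

Let $U$ be the union of all connected open subsets of fibers that satisfy \eqref{trap}. The map $f$, its inverse and the holonomies are homeomorphisms between fibers that preserve $K$ and $K'$. So they preserve \eqref{trap}, and $U$ is invariant and $su$-saturated.

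A fiber is joined to every nearby fiber by one short stable holonomy and one short unstable holonomy, which depend continuously on the second fiber. Hence $U$ is open. It meets $K$, so it meets $\Lambda$ in positive measure. By ergodicity, it contains $\Lambda$ modulo zero.

Define $U'$ in the same way, with the roles of $K$ and $K'$ exchanged. Suppose that $U$ meets $U'$. Then two sets $D$ and $D'$, taken from the two families, meet in some fiber. We have $\partial D\subset K$ and $D'\cap K=\emptyset$. Since $D'$ is connected, it is contained in $D$. This is impossible, because $D'$ meets $K'$ and $D$ does not. Thus $U\cap U'=\emptyset$.

\emph{Item (2).} The set $K$ contains $\Lambda$ modulo zero. By (A.2), with the roles of the components exchanged, it meets every other component in $Z$ in a null set. If $Z$ has full measure, then $K=\Lambda$ modulo zero.

\emph{Item (3).} A transitive map has no two disjoint non-empty invariant open sets. So item (1) and (A.1) give ergodicity. Conversely, ergodicity implies transitivity, because $m$ has full support.

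\emph{Item (4).} The open sets $U$ and $U'$ of item (1) are disjoint and $su$-saturated. They cannot exist if $f$ is essentially accessible, so $f$ is ergodic. Every power $f^k$, $k\ge1$, satisfies the same hypotheses and is therefore ergodic too.

Since $T$ is Anosov and $\lambda>0$, the measure $m$ has no zero Lyapunov exponents. By Pesin's theorem \cite{pesin}, such an ergodic system splits into finitely many cyclically permuted pieces, on each of which the return map is Bernoulli. All powers of $f$ are ergodic, so there is only one piece. \qed

\end{document}
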